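# The rational first integrals of the higher pentagram maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gekhtman, Shapiro, Tabachnikov and Vainshtein proved that their cluster maps $\overline T_k$ are completely integrable on the hypersurface $\prod p_iq_i=c$ when $c=1$. They reported numerical evidence of non-integrability for all other $c$. We prove that complete integrability holds if and only if $c$ is a root of unity, and we determine the whole field of rational first integrals for every $k$, $n$ and $c$. The last result is new also for $c=1$. For the pentagram map on twisted polygons, it shows that Schwartz's list of invariants is complete up to algebraic dependence.

## 1. Introduction

### The maps

We work over $\mathbb C$. Fix $2\le k\le n$ and put
$$m=k-1,\qquad d=\gcd(n,m),\qquad g=n-d\ge1 .$$
Generalizing Glick's description of the pentagram map [Gl], the paper [GSTV1] introduced the cluster transformation
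$$\overline T:\qquad p_i^*=q_{i+k}\,\frac{(1+p_i)(1+p_{i+k})}{(1+p_{i+1}^{-1})(1+p_{i+m}^{-1})},\qquad q_i^*=\frac1{p_i}\qquad(i\in\mathbb Z/n).\tag{1}$$
It preserves each hypersurface $X_c=\{\prod p_iq_i=c\}\subset(\mathbb C^*)^{2n}$.

Let $Y_c\cong(\mathbb C^*)^{2n}$ be the space of pairs of nowhere zero sequences $(a_i,b_i)_{i\in\mathbb Z}$ with $a_{i+n}=ca_i$ and $b_{i+n}=cb_i$. It carries the birational map
$$T:\qquad a_i^*=a_{i+1}\frac{\sigma_{i+m}}{\sigma_i},\qquad b_i^*=b_i\frac{\sigma_{i+m}}{\sigma_i},\qquad \sigma_i=b_i+a_{i+1}.\tag{2}$$
The formulas $p_i=a_{i+1}/b_i$, $q_i=b_i/a_i$ identify $X_c$ with the quotient of $Y_c$ by the scalings $(a,b)\mapsto(ta,tb)$, and $T$ descends to $\overline T$. Both maps preserve Poisson brackets of rank $2g$ (Section 2). The Casimir functions on $Y_c$ are generated by
$$\alpha_s=\prod_{h=0}^{n/d-1}a_{s+hd},\qquad \beta_s=\prod_{h=0}^{n/d-1}b_{s+hd}\qquad(0\le s<d).$$
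As usual, *completely integrable* means that there are $\dim-g$ algebraically independent rational integrals in involution.

In the notation of [GSTV1], $x_i=b_i$ and $y_i=a_{i+1}$, and their $q_i$ is our $q_{i+\lfloor k/2\rfloor}$. Their maps $T_k$ (on $Y_1$) and $\overline T{}^c_k$ (on $X_c$) are $T$ and $\overline T$ composed with a shift of indices. The case $k=3$, $c=1$ is the pentagram map.

Let $\mathcal I(X_c)$ and $\mathcal I(Y_c)$ denote the fields of rational functions invariant under some iterate of $\overline T$ and $T$ respectively. We use $\mathcal I(Y_c)$ only when $c$ is a root of unity. In all cases considered, the shift has finite order and commutes with the map, so these fields do not depend on the indexing convention.

### Previous results

The main theorem of [GSTV1] (Theorem 4.4 and Corollary 4.5, proved in [GSTV2]) is complete integrability for $c=1$. For $k=3$ this is due to Schwartz [Sc] and Ovsienko, Schwartz and Tabachnikov [OST]. Later work linearized the case $c=1$ on Jacobians: see Soloviev [So] and Weinreich [We] for $k=3$, and [GK, Fo, GI2] for general dimer systems. Izosimov [Iz] interpreted the maps as refactorizations of difference operators.

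These results construct integrals but do not exclude further ones. Schwartz conjectured that his invariants are the complete list for the pentagram map on twisted polygons [Sc, §1.2].

For $c\ne1$, Remark 4.6 of [GSTV1] says: "Numerical evidence suggests that $\overline T{}^c_k$ is not integrable whenever $c\ne1$." Bershtein, Gavrylenko and Marshakov [BGM] interpreted the passage to $c\neq1$ as deautonomization. The smallest case $n=k=2$ is a $q$-Painlevé equation. For these second-order equations, the special role of roots of unity is known from the geometry of Halphen surfaces [Sa]. Joshi and Roffelsen [JR] constructed an explicit integral of $q\mathrm P_{\mathrm I}$ at roots of unity. Casale and Roques [CR] gave a Galois-theoretic obstruction to the integrability of rational symplectic maps.

### Results

**Theorem A.** *Let $c$ be a root of unity. The $n+d$ homogeneous polynomials $I_{je}$ on $Y_c$ defined in (7) are algebraically independent, Poisson commute, and are invariant under $T$ and under the shift. Both $T$ on $Y_c$ and $\overline T$ on $X_c$ are completely integrable.*

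**Theorem B.** *Let $c$ be a root of unity of order $N\ge1$.*

1. *A general common level set of the $I_{je},\alpha_s,\beta_s$ is isomorphic to a dense open subset of the Jacobian of a curve of genus $g$, and $T^{Nn}$ acts on it as a translation.*
2. *For a very general level set, this translation has Zariski dense orbits.*
3. *We have $\mathcal I(Y_c)=\mathbb C(I_{je},\alpha_s,\beta_s)$, and $\mathcal I(X_c)$ is its subfield of elements of degree zero.*

**Theorem C.** *If $c\in\mathbb C^*$ is not a root of unity, then*
$$\mathcal I(X_c)=\mathbb C(\alpha_s/\alpha_0,\ \beta_s/\beta_0:\ 0<s<d).$$
*In particular, every rational integral of every iterate of $\overline T$ is a Casimir function. If $\gcd(n,k-1)=1$, every such integral is constant.*

**Corollary.** *The map $\overline T{}^c_k$ is completely integrable if and only if $c$ is a root of unity.*

Theorems A and B(1) were known for $c=1$. To my knowledge the rest is new for all $n\ge3$, including B(2) and B(3) for $c=1$. Here are three consequences.

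* For $k=3$ and $c=1$, Schwartz's invariants are $2\lfloor n/2\rfloor+2=n+d$ independent functions. By Theorem B, every rational invariant of every iterate of the pentagram map on twisted polygons is algebraic over them. This proves his conjecture for rational invariants.
* If $d=1$ and $c$ is not a root of unity, a very general orbit is Zariski dense in $X_c$. Indeed, this holds for any dominant rational self-map of a complex variety with no nonconstant invariant rational function [AC].
* For real $c$ and rational integrals, the suggestion in [GSTV1] is correct with exactly one exception, $c=-1$. In that case $x_{i+n}=-x_i$ and $y_{i+n}=-y_i$, and one integral is $J^n/(x_1\cdots x_n)^2$, where
$$J=\sum_{i=1}^n\Big(\sigma_i^2+2\sum_{h=1}^{k-2}\sigma_i\sigma_{i+h}+2y_i\sigma_{i+k-1}\Big).$$
In the notation of Section 3, $J=\frac12\operatorname{Tr}L^2$.

**Sources of the methods.** Passing to an $N$-fold period is the device used in [JR] and in the theory of lattice operators with rational magnetic flux. Our test point in Section 4 imitates Chambers' relation [Ch]. The operator formalism follows [Iz], and the reconstruction of a matrix from its kernel bundle is classical [Be]. Section 5 uses Lefschetz's monodromy argument. Divisors of the type considered there were shown to have infinite order in [GI1], and we include a short proof. Section 6 begins with Darboux's idea of factoring an integral into semi-invariant polynomials.

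## 2. The Poisson structure

In this section $c\in\mathbb C^*$ is arbitrary. The vector fields
$$U_i=a_i\partial_{a_i}+b_{i-1}\partial_{b_{i-1}},\qquad V_i=a_i\partial_{a_i}+b_i\partial_{b_i}$$
on $Y_c$ depend only on $i \bmod n$. Put
$$\Pi=\sum_{i\in\mathbb Z/n}\ \sum_{h=1}^mU_{i+h}\wedge V_i .$$
This bivector is constant in logarithmic coordinates, so it is Poisson. For a function $H$, write $u_i=U_iH$ and $v_i=V_iH$. Then $\sum u_i=\sum v_i$, and
$$\{H,\log a_i\}=\sum_{h=1}^m(u_{i+h}-v_{i-h}),\qquad \{H,\log b_i\}=\sum_{h=1}^m(u_{i+h}-v_{i+1-h}).\tag{3}$$
For $c=1$ and $n\ge2k-1$, this is the bracket of [GSTV1, Proposition 4.2].

From (3) we get $\{H,\log p_i\}=u_{i+m+1}-u_{i+1}$ and $\{H,\log q_i\}=v_{i-m}-v_i$. So $X_c$ inherits the cluster bracket, given by $\{p_i,p_j\}=\{q_i,q_j\}=0$ and
$$\{\log p_i,\log q_j\}=\delta_{j,i}+\delta_{j,i+k}-\delta_{j,i+1}-\delta_{j,i+m}.\tag{4}$$

These formulas show that, on either space, $H$ is a Casimir exactly when $u$ and $v$ are $d$-periodic. A monomial has this property exactly when its exponents in $a$ and in $b$ are $d$-periodic. The Hamiltonian fields of the logarithmic coordinates generate the action of a subtorus, so the Casimir field is generated by monomials.

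The Casimir field of $Y_c$ is therefore $\mathbb C(\alpha_s,\beta_s)$, and that of $X_c$ is its degree zero part. Both brackets have rank $2g$. Defining $\alpha_s,\beta_s$ for all $s\in\mathbb Z$ by the same products, we have
$$\alpha_{s+d}=c\alpha_s,\quad \beta_{s+d}=c\beta_s,\qquad \alpha_s\circ T=c^{m/d}\alpha_{s+1},\quad \beta_s\circ T=c^{m/d}\beta_s.\tag{5}$$

**Lemma 1.** *The map $T$ preserves $\Pi$. Hence $\overline T$ is also Poisson.*

*Proof.* Put $W_i=\sum_{h=1}^mV_{i-h}$ and $t_i=b_i/\sigma_i$. Then $W_{i+1}-W_i=V_i-V_{i-m}$ and $\Pi=\sum U_i\wedge W_i$. Logarithmic differentiation of (2) gives $T_*U_{i+1}=V_{i-m}$ and
$$T_*V_i=V_{i-1}+V_i-U_i-t_i(W_{i+1}-W_i)-(1-t_{i-1})(W_i-W_{i-1}).$$
Thus $T_*\Pi=\sum W_i\wedge T_*V_i$. The terms containing the $t_i$ cancel, and
$$T_*\Pi-\Pi=\sum_i\big[(W_i+W_{i+1})\wedge V_i-W_i\wedge W_{i+1}\big]=\sum_i(W_{i+1}+W_{i+m})\wedge V_i .$$
The last sum is $\sum_i\sum_{h=0}^{m-1}(V_{i-h}+V_{i+h})\wedge V_i=0$. ∎

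## 3. Commuting integrals at roots of unity

In Sections 3–5, $c$ has order $N$ and $\ell=Nn$. The sequences $a$ and $b$ are then $\ell$-periodic.

Let $S$ be the shift operator $(S\psi)_i=\psi_{i+1}$. Consider the algebra of formal series $M=\sum_{h\ge h_0}f^{(h)}S^h$ whose coefficients are $\ell$-periodic sequences. The element $z=S^\ell$ is central. The action on sequences with $\psi_{i+\ell}=z\psi_i$ identifies this algebra with $\mathrm{Mat}_\ell(\mathbb C((z)))$.

Put $\operatorname{Tr}M=\sum_{i\bmod\ell}f^{(0)}_i$. This is the coefficient of $z^0$ in the matrix trace. Write $M=M_{\le0}+M_{>0}$ according to powers of $S$. Define
$$A=a+bS,\qquad B=S^m(S-1),\qquad L=B^{-1}A,\qquad R(\lambda,z)=\det(A-\lambda B).$$

Since $S^nAS^{-n}=cA$ and $c^\ell=1$, we have $R(c\lambda,z)=R(\lambda,z)$. Hence $R(\lambda,z)=Q(\mu,z)$ for a polynomial $Q$, where $\mu=\lambda^N$.

Substitute $z=w^\ell$ and $\nu=\lambda w^m$, and write a quasi-periodic sequence as $w^i$ times a periodic one. With $S_0$ the cyclic shift on $\mathbb C^{\mathbb Z/\ell}$, this gives
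$$Q=\det K(w,\nu),\qquad K(w,\nu)=a+w\,bS_0+\nu S_0^m-w\nu S_0^{m+1}.\tag{6}$$
The determinant has degree at most $\ell$ in each of $w$ and $\nu$, and $\mu^jz^e=\nu^{Nj}w^{N(ne-mj)}$. So the exponents of $Q$ lie in the parallelogram
$$\Delta=\{(j,e):\ 0\le j\le n,\ \ 0\le ne-mj\le n\}.$$
The coefficient of $\mu^n$ is $\det(-B)$. We define the $I_{je}$ by
$$Q(\mu,z)=\pm\mu^nz^m(1-z)+\sum_{(j,e)\in\Delta\cap\mathbb Z^2,\ j<n}I_{je}\,\mu^jz^e.\tag{7}$$
The polynomial $I_{je}$ is homogeneous of degree $N(n-j)$ in $(a,b)$.

For each of the $d$ values $0\le j<n$ with $n\mid mj$, the sum has two terms, both on the boundary of $\Delta$. For every other $j$ it has one term, in the interior. So there are $g$ *interior* and $2d$ *boundary* coefficients, $n+d$ in all.

**Lemma 2.** *Let $A^*,L^*$ be the operators attached to $T(a,b)$. Then $L^*\Lambda=\Lambda L$, where*
$$\Lambda=(S-1)^{-1}\sigma S=a+S^mL.\tag{8}$$
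*The $I_{je}$ are invariant under $T$ and under the shift.*

*Proof.* We have $\sigma S=(S-1)a+A=SA-(S-1)bS$. This proves the equality in (8), and also gives $\Lambda=S^{m+1}L-bS$. Using both expressions for $\Lambda$, and indicating a sequence by its $i$th entry, we get
$$A^*\Lambda=\frac{\sigma_{i+m}}{\sigma_i}\Big(a_{i+1}(S^{m+1}L-b_iS)+b_i(a_{i+1}S+S^{m+1}L)\Big)=\sigma_{i+m}S^{m+1}L=B\Lambda L .$$
So $L^*$ is conjugate to $L$. The shift conjugates $L$ by $S$. Both operations preserve $R=\det B\cdot\det(L-\lambda)$. ∎

**Lemma 3.** *The $I_{je}$ Poisson commute.*

*Proof.* Let $H$ be one of them, and fix a point of $Y_c$. The differential of a coefficient of the characteristic polynomial of $L$ is the trace of $\delta L$ times a polynomial in $L$. Since $\delta L=LA^{-1}\delta A$, we can write
$$\delta H=\tfrac1N\operatorname{Tr}(MA^{-1}\delta A)$$
for some $M$ commuting with $L$.

For variations within $Y_c$, the operator $A^{-1}\delta A$ commutes with $S^n$. Also $S^nLS^{-n}=cL$. We may therefore average $M$ over conjugation by powers of $S^n$ and assume that its coefficients are $n$-periodic.

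Put $M'=AMA^{-1}=BMB^{-1}$. Let $\chi$ be the indicator of $i+n\mathbb Z$. The variations $\delta A=A\chi$ and $\delta A=\chi A$ are $U_i$ and $V_i$. So the coefficients of $S^0$ in $M$ and $M'$ are $u_i=U_iH$ and $v_i=V_iH$.

Suppose that $D=fS^h+f'S^{h+1}$ satisfies $M'D=DM$, as $A$ and $B$ do. Then
$$M'_{>0}D-DM_{>0}=DM_{\le0}-M'_{\le0}D=f'_i\,(u_{i+h+1}-v_i)\,S^{h+1}.\tag{9}$$
Indeed, the first expression contains only powers $\ge h+1$ of $S$, and the second only powers $\le h+1$.

Since $\sum u_i=\sum v_i$, there is an $n$-periodic sequence $\xi$ with $\xi_{i+1}-\xi_i=u_{i+1}-v_{i-m}$. Put $P=M_{>0}+\xi_i$ and $P'=M'_{>0}+\xi_{i+m}$. By (9), $P'B=BP$ and
$$P'A-AP=a_i(\xi_{i+m}-\xi_i)+b_i(\xi_{i+m}-\xi_{i+1}+u_{i+1}-v_i)S .$$
By (3), the right side is $\{H,A\}$. Hence $\{H,L\}=B^{-1}(P'A-AP)=[P,L]$, and so $\{H,R\}=0$. ∎

## 4. The level sets

The boundary coefficients $I_{je}$ are the coefficients of $\det(a+\nu S_0^m)$ and $\det(bS_0-\nu S_0^{m+1})$. These determinants factor over the cycles of $i\mapsto i+m$ on $\mathbb Z/\ell$. The product of the $a_i$ along such a cycle is a root of unity times a positive power of some $\alpha_s$, and likewise for $b$ and $\beta_s$. So the boundary coefficients are polynomials in the $\alpha_s,\beta_s$, and the $\alpha_s,\beta_s$ are algebraic over them.

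Define
$$\Phi=(\text{interior }I_{je};\ \alpha_s,\beta_s):\ Y_c\to\mathbb C^{n+d}.$$
The polynomial $Q$ is constant on the fibres of $\Phi$. By (5) and Lemma 2, $T^\ell$ preserves each fibre.

Call a polynomial with exponents in $\Delta$ *admissible* if its four vertex coefficients are nonzero and its four edge polynomials have no multiple roots in $\mathbb C^*$. The closure $C$ of its zero set in the toric surface of $\Delta$ then avoids the torus-fixed points and crosses the boundary transversally. Call the polynomial *smooth* if, in addition, it has no singular zero in $(\mathbb C^*)^2$. In that case $C$ is a smooth connected curve whose genus is the number $g$ of interior lattice points [Kh].

The edges $j=n$ and $j=0$ each contribute one boundary point of $C$. Call these points $O$ and $O'$. The function $\mu$ has a simple pole at $O$ and a simple zero at $O'$. The function $z$ has degree $n$ and is finite and nonzero at both points. Put
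$$E=(z)_0-nO,$$
where $(z)_0$ is the divisor of zeros of $z$. The divisor $E$ has degree zero and is supported on the boundary.

**Proposition 4.** *Let $Z$ be a nonempty fibre of $\Phi$, with its reduced structure, whose polynomial $Q$ is smooth. There is an open immersion $\theta:Z\to\operatorname{Jac}C$ such that*
$$\theta(T^\ell\zeta)=\theta(\zeta)+[E]$$
*whenever the first $\ell$ iterates of $\zeta\in Z$ are defined in $Y_c$.*

*Proof.* **Step 1: kernel bundles.** Let $\widehat C\subset\mathbb P^1\times\mathbb P^1$ be the curve $\det K(w,\nu)=0$, of bidegree $(\ell,\ell)$. Its part in the torus is the preimage of $\{Q=0\}$ under the isogeny
$$(w,\nu)\mapsto(\mu,z)=(\nu^Nw^{-mN},\,w^\ell).$$
It meets each of the four lines $w=0,\infty$ and $\nu=0,\infty$ in $\ell$ distinct points, none of them a corner. So $\widehat C$ is smooth and connected, and $C=\widehat C/G$, where $G$ is the kernel of the isogeny.

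Choose a primitive $\ell$th root of unity $\gamma$ with $\gamma^n=c$. This is possible because $(\mathbb Z/\ell)^\times\to(\mathbb Z/N)^\times$ is onto. Then $G\cong\mathbb Z/\ell\times\mathbb Z/N$, with generators $(\gamma,\gamma^m)$ and $(1,c)$.

For $\zeta\in Z$, regard $K=K_\zeta$ as a map $\mathcal O^\ell\to\mathcal O(1,1)^\ell$. Since $\widehat C$ is smooth, $K_\zeta$ has corank exactly one at each of its points. The kernels form a line bundle $\mathcal L_\zeta\subset\mathcal O_{\widehat C}^\ell$. The transpose of $K_\zeta$ gives an exact sequence on $\mathbb P^1\times\mathbb P^1$:
$$0\to\mathcal O(-1,-1)^\ell\to\mathcal O^\ell\to\mathcal L_\zeta^{-1}\to0 .$$
The sheaf $\mathcal O(-1,-1)$ has no cohomology, so
$$H^0(\mathcal L_\zeta^{-1})=(\mathbb C^\ell)^*,\qquad H^1(\mathcal L_\zeta^{-1})=0.\tag{10}$$
In particular, $\deg\mathcal L_\zeta$ does not depend on $\zeta$.

**Step 2: descent to $C$.** With $\Gamma=\operatorname{diag}(\gamma^i)$, we have
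$$K(\gamma w,\gamma^m\nu)=\Gamma^{-1}K(w,\nu)\Gamma,\qquad K(w,c\nu)=c\,S_0^{-n}K(w,\nu)S_0^n .$$
So $\Gamma^{-1}$ and $S_0^{-n}$ lift the generators of $G$ to every $\mathcal L_\zeta$. These matrices have orders $\ell$ and $N$ and commute up to a scalar. Conjugation by them therefore defines an action of $G$ on the line bundle $\mathcal Hom(\mathcal L_\zeta,\mathcal L_{\zeta'})$, for any $\zeta=(a,b)$ and $\zeta'=(a',b')$ in $Z$.

We claim that stabilizers act trivially on the fibres of this bundle. Nontrivial stabilizers occur only on the four boundary lines. On each line, an $n$-periodic invertible diagonal matrix $\eta$ carries $\ker K_\zeta$ to $\ker K_{\zeta'}$. By (6), it is enough to solve

* $\eta_{i+m}/\eta_i=a_i'/a_i$ on $w=0$;
* $\eta_{i+m+1}/\eta_{i+1}=b_i'/b_i$ on $w=\infty$;
* $\eta_{i+1}/\eta_i=a_i'b_i/(a_ib_i')$ on $\nu=0$;
* $\eta_i=1$ on $\nu=\infty$.

These equations have $n$-periodic solutions because $\zeta$ and $\zeta'$ have the same $\alpha_s$ and $\beta_s$. Such an $\eta$ commutes with $\Gamma$ and $S_0^n$, which proves the claim.

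Hence $\mathcal Hom(\mathcal L_\zeta,\mathcal L_{\zeta'})$ descends to a line bundle of degree zero on $C$. Fix $\zeta_0\in Z$, and let $\theta(\zeta)$ be the descent of $\mathcal Hom(\mathcal L_{\zeta_0},\mathcal L_\zeta)$. The construction works on $\widehat C\times Z$, so $\theta$ is a morphism.

**Step 3: injectivity.** Suppose $\theta(\zeta)=\theta(\zeta')$. Then there is a $G$-invariant isomorphism $\mathcal L_\zeta\to\mathcal L_{\zeta'}$. By (10), it is the restriction of a unique constant matrix. By uniqueness this matrix commutes with $\Gamma$, so it is diagonal. At $(w,\nu)=(1,\infty)$ both kernels are spanned by $(1,\dots,1)$, so it is scalar. Thus $K_\zeta$ and $K_{\zeta'}$ have the same kernels everywhere on $\widehat C$.

The $\ell$ points with $w=0$ now show that $S_0^{-m}a$ and $S_0^{-m}a'$ have the same $\ell$ distinct eigenvalues, with the same eigenlines. So $a=a'$. The points with $w=\infty$ give $b=b'$ in the same way.

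Every component of $Z$ has dimension at least $2n-(n+d)=g$. Since $\theta$ is injective, every component has dimension $g$, and its image contains a dense open subset of $\operatorname{Jac}C$. Injectivity then forces $Z$ to be irreducible and $\theta$ to be birational. By Zariski's main theorem, $\theta$ is an open immersion.

**Step 4: the dynamics.** By Lemma 2, $\Lambda$ defines a rational section $\phi$ of $\mathcal Hom(\mathcal L_\zeta,\mathcal L_{T\zeta})$. By (8), for a local generator $\psi$ of $\mathcal L_\zeta$,
$$\phi(\psi)=(a+\nu S_0^m)\psi,\qquad (wS_0-1)\,\phi(\psi)=w\,\sigma S_0\psi .$$
The first formula shows that $\phi$ has simple poles along $\nu=\infty$ and no other poles. The second shows that it has simple zeros along $w=0$ and no other zeros; at $w=\infty$, divide it by $w$. So $\operatorname{div}\phi=(w)_0-(\nu)_\infty$.

The first generator of $G$ fixes $\phi$, and the second multiplies it by $c^{-1}$. Composing $\ell$ successive maps $\phi$ therefore gives a $G$-invariant rational section of $\mathcal Hom(\mathcal L_\zeta,\mathcal L_{T^\ell\zeta})$. Its divisor is $\ell(w)_0-\ell(\nu)_\infty$. This is the pullback of $E$, because $O$ pulls back to $N(\nu)_\infty$. Hence $\theta(T^\ell\zeta)-\theta(\zeta)=[E]$. ∎

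**Proof of Theorems A and B(1).** Consider the point $a_i=\gamma^i$, $b_i=2\gamma^i$ of $Y_c$. There $SAS^{-1}=\gamma A$, so $R$ is a polynomial in $\lambda^\ell$, and
$$Q=\pm\big(1-(-2)^\ell z\big)\pm\mu^nz^m(1-z).$$
Its edge polynomials are binomials, so it is admissible. In the torus, $\partial_\mu Q=0$ forces $z=1$, where $Q\neq0$. So this $Q$ is smooth, and hence $Q$ is smooth at a general point of $Y_c$. Proposition 4 now gives Theorem B(1).

It also shows that $\Phi$ has a fibre of dimension $g=2n-(n+d)$, so $\Phi$ is dominant. The $\alpha_s,\beta_s$ are algebraic over the boundary coefficients. Therefore all $n+d$ polynomials $I_{je}$ are algebraically independent. With Lemmas 1–3, this proves Theorem A on $Y_c$.

On $X_c$, take the functions $I_{je}/I_{n-1,m}^{\,n-j}$ with $(j,e)\ne(n-1,m)$. They have degree zero, and they are $n+d-1=\dim X_c-g$ independent integrals in involution. ∎

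## 5. There are no further integrals

**Proposition 5.** *If the coefficients $I_{je}\in\mathbb C$ in (7) are algebraically independent over $\mathbb Q$, then $\mathbb Z[E]$ is Zariski dense in $\operatorname{Jac}C$.*

*Proof.* Let $\mathcal A$ be the variety of all admissible polynomials and $\mathcal B\subset\mathcal A$ the open set of smooth ones. We use three standard facts.

* The projective dual of an irreducible complex variety is irreducible. If it is a hypersurface, its general point is a hyperplane tangent to the smooth locus at exactly one point, with an ordinary quadratic singularity there [GKZ, Ch. 1].
* The monodromy around a one-nodal curve in a family with smooth total space is $x\mapsto x\pm\langle x,\delta\rangle\delta$, where $\delta$ is the vanishing cycle. Also, small loops around smooth points of an irreducible hypersurface are conjugate in the fundamental group of its complement [Vo, Ch. 3].
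* In a smooth projective family over a smooth connected base, each monodromy-invariant rational cohomology class of a fibre is the restriction of a class on any smooth compactification of the total space [De, Théorème 4.1.1].

**Step 1: a pencil.** The discriminant $\mathcal A\setminus\mathcal B$ is an open part of the cone over the dual of the toric surface. Choose a monomial $\chi$ whose exponent is interior to $\Delta$. For general $Q\in\mathcal B$, the line $\{Q+t\chi:t\in\mathbb C\}$ lies in $\mathcal A$. It meets the discriminant only transversally, at smooth points corresponding to one-nodal curves. This follows from the first fact and from generic smoothness of the projection of the discriminant along $\chi$.

The total space of this pencil contains $(\mathbb C^*)^2$ as a dense open set, with $t=-Q/\chi$. So it is a rational surface, and its smooth compactifications have $H^1=0$.

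**Step 2: the monodromy is irreducible.** By the third fact and Poincaré duality, the monodromy of the pencil fixes no nonzero class in $H_1(C,\mathbb Q)$. This monodromy is generated by the loops around the nodal fibres. A class orthogonal to all the vanishing cycles would be fixed, so the vanishing cycles span $H_1(C,\mathbb Q)\ne0$.

By the second fact, the vanishing cycles are conjugate up to sign under $\pi_1(\mathcal B)$. A nonzero $\pi_1(\mathcal B)$-invariant subspace pairs nontrivially with some vanishing cycle. It therefore contains that cycle, and hence all of them. So $H_1(C,\mathbb Q)$ is an irreducible representation of $\pi_1(\mathcal B)$.

It also follows that no vanishing cycle is homologous to zero. So every fibre of the pencil over a finite $t$ is irreducible.

**Step 3: $E$ has infinite order on the generic curve over $\mathbb C(\mathcal B)$.** Suppose that $r[E]=0$ with $r\ge1$. Then this holds over all of $\mathcal B$, and so on the generic fibre of the pencil. On that fibre $rE=\operatorname{div}f$ for some $f\in\mathbb C(\mu,z)$.

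Since $E$ lies on the boundary, the divisor of $f$ on $(\mathbb C^*)^2$ is supported on fibres of $t$. These fibres are reduced and irreducible. After dividing $f$ by a rational function of $t$, we may therefore assume that $f$ is a unit on the torus, that is, a constant times $\mu^jz^e$. Its orders at $O'$ and $O$ are $j$ and $-j$. The coefficients of $rE$ at these points are $0$ and $-rn$, a contradiction.

**Step 4: conclusion.** In the Jacobian of the generic curve, consider the identity component of the Zariski closure of $\mathbb Z[E]$. It is an abelian subvariety defined over $\mathbb C(\mathcal B)$, and it is nonzero by Step 3. It spreads out over a Zariski open subset of $\mathcal B$, whose fundamental group surjects onto $\pi_1(\mathcal B)$. Its rational first homology is therefore an invariant subspace. By Step 2, it is the whole Jacobian.

The family and $E$ are defined over $\mathbb Q$, and Zariski density is unaffected by extension of the ground field. So $\mathbb Z[E]$ is dense for every $Q\in\mathcal B$ whose coefficients are all algebraically independent over $\mathbb Q$. The polynomial in the statement becomes such a polynomial when $Q$ and $z$ are rescaled by two further independent transcendentals. This rescaling does not change the pair $(C,E)$. ∎

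**Proof of Theorem B(2) and B(3).** Part (2) follows from Propositions 4 and 5. Since the Jacobian is connected, every nonzero multiple of $[E]$ also generates a dense subgroup.

Let $F\in\mathcal I(Y_c)$. It is invariant under some power of $T^\ell$, so it is constant on very general fibres of $\Phi$. Thus $dF$ is linearly dependent on the differentials of the components of $\Phi$ on a Zariski dense set. So $F$ is algebraic over the field $\mathbb C(\Phi)=\mathbb C(I_{je},\alpha_s,\beta_s)$.

The general fibre of $\Phi$ is irreducible, so $\mathbb C(\Phi)$ is algebraically closed in $\mathbb C(Y_c)$. Hence $F\in\mathbb C(\Phi)$. Conversely, $T^\ell$ fixes $\mathbb C(\Phi)$. The statement for $X_c$ follows by taking elements of degree zero. ∎

## 6. Proof of Theorem C

Now suppose that $c$ is not a root of unity. Write (1) as
$$p_j^*=q_{j+k}\,p_{j+1}p_{j+m}\,\varphi_j(p),\qquad q_j^*=1/p_j,\qquad \varphi_j(p)=\frac{(1+p_j)(1+p_{j+k})}{(1+p_{j+1})(1+p_{j+m})}.$$
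The coordinate ring $\mathcal R$ of $X_c$ is a Laurent polynomial ring in $2n-1$ variables. It is graded by *weight* with respect to the action
$$\rho_\varepsilon(p,q)=(\varepsilon p,\ \varepsilon^{-1}q).$$
This action does not commute with $\overline T$. As $\varepsilon\to0$ and $\varepsilon\to\infty$, the map $\rho_\varepsilon^{-1}\overline T\rho_\varepsilon$ tends respectively to the automorphisms
$$T_-:\ p_j^*=q_{j+k}p_{j+1}p_{j+m},\qquad T_+:\ p_j^*=q_{j+k}p_jp_{j+k}$$
of $X_c$, with $q_j^*=1/p_j$ in both cases. Fix $\gamma$ with $\gamma^n=c$. It is not a root of unity.

**Lemma 6.** *Let $f\in\mathcal R$ be nonzero and homogeneous of weight $s$. If $f\circ T_+=\kappa f$ or $f\circ T_-=\kappa f$ with $\kappa\in\mathbb C^*$, then $\kappa\gamma^{-s}$ is a root of unity.*

*Proof.* The coordinates $(p,\hat q)=(p,q/\gamma)$ identify $X_c$ with the group $\{\prod p_i\hat q_i=1\}$. In these coordinates $T_\pm=\rho_\gamma\circ T_\pm^0$, where $T^0_\pm$ is a group automorphism. So $f\circ T^0_\pm=\kappa\gamma^{-s}f$. The automorphism $T^0_\pm$ must then permute the finitely many characters occurring in $f$. Hence some power of it fixes $f$. ∎

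**Lemma 7.** *A rational function $F$ on $X_c$ that is invariant under $\overline T$ and under the shift is invariant under every $\rho_\varepsilon$.*

*Proof.* Assume $F\ne0$, and write $F=F_1/F_2$ with $F_1,F_2$ coprime in $\mathcal R$. The map $\overline T$ is an isomorphism from $\{\prod(1+p_i)\ne0\}$ onto $\{\prod(1+q_i)\neq0\}$. So $F_1\circ\overline T$ and $F_2\circ\overline T$ are coprime in the factorial ring $\mathcal R[\prod(1+p_i)^{-1}]$.

Invariance of $F$ then implies that $\overline T$ multiplies $F_1$ and $F_2$ by the same unit of this ring. Such a unit is a constant times a monomial times a product of integer powers of the $1+p_i$.

Let $f_1$ be the product of the $n$ shifts of $F_1$, and $f_2$ that of $F_2$. Then $F^n=f_1/f_2$. Using $\prod q_i=c/\prod p_i$, we obtain $\kappa\in\mathbb C^*$ and $e,e'\in\mathbb Z$ such that
$$f\circ\overline T=\kappa\,f\,\prod_ip_i^{e'}(1+p_i)^e\qquad\text{for both } f=f_1 \text{ and } f=f_2.\tag{11}$$

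Let $f_-$ and $f_+$ be the components of $f$ of lowest and highest weight, and let $s_-$ and $s_+$ be these weights. Compose (11) with $\rho_\varepsilon$ and compare leading terms.

* As $\varepsilon\to0$, the two sides have leading terms $\varepsilon^{s_-}f_-\circ T_-$ and $\kappa\varepsilon^{s_-+ne'}f_-\prod p_i^{e'}$. So $e'=0$ and $f_-\circ T_-=\kappa f_-$.
* As $\varepsilon\to\infty$, they have leading terms $\varepsilon^{s_+}f_+\circ T_+$ and $\kappa\varepsilon^{s_++ne}f_+\prod p_i^{e}$. So $e=0$ and $f_+\circ T_+=\kappa f_+$.

Since $\gamma$ is not a root of unity, $\kappa\gamma^{-s}$ is a root of unity for at most one integer $s$. By Lemma 6, the lowest and highest weights of $f_1$ and $f_2$ all equal that integer. So $F^n$ is invariant under every $\rho_\varepsilon$. Since $\mathbb C^*$ is connected, so is $F$. ∎

**Lemma 8.** *A rational function $F$ on $X_c$ that is invariant under $\overline T$ and every $\rho_\varepsilon$ is a Casimir.*

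*Proof.* The function $F$ is invariant under the commutator $\overline T^{-1}\rho_\varepsilon^{-1}\overline T\rho_\varepsilon$. This map fixes $p$ and multiplies $q_{j+k}$ by $\varphi_j(\varepsilon p)/\varphi_j(p)$. Differentiating in $\varepsilon$ and using (4), we get
$$\sum_{i\in\mathbb Z/n}\frac{p_i}{1+\varepsilon p_i}\,\{\log p_i,F\}=0$$
identically in $\varepsilon$. The coefficients have distinct poles in $\varepsilon$, so they are linearly independent over $\mathbb C(X_c)$. Hence $\{p_i,F\}=0$ for all $i$. Since $\overline T$ is Poisson, we also have $\{q_i,F\}\circ\overline T=\{1/p_i,F\}=0$. ∎

To finish the proof of Theorem C, let $F\in\mathcal I(X_c)$. Its orbit under the commutative group generated by $\overline T$ and the shift is finite. The elementary symmetric functions of this orbit are Casimirs, by Lemmas 7 and 8. So $F$ is algebraic over the Casimir field, and is therefore itself a Casimir.

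By Section 2, the Casimir field of $X_c$ is $\mathcal K(t)$, where
$$\mathcal K=\mathbb C(\alpha_s/\alpha_0,\ \beta_s/\beta_0:\ 0<s<d),\qquad t=\alpha_0/\beta_0 .$$
By (5), $\overline T^{\,d}$ fixes $\mathcal K$ pointwise and multiplies $t$ by $c$. Since $c$ is not a root of unity, the elements of $\mathcal K(t)$ fixed by some iterate are exactly those of $\mathcal K$. This proves Theorem C. ∎

The field $\mathcal K$ has transcendence degree $2d-2<n+d-1=\dim X_c-g$. So the Corollary follows from Theorems A and C.
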